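# The kinetic limit of a weakly disordered Hartree–Fock Fermi gas at fixed interaction strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Rodnianski derived a linear Boltzmann equation for a homogeneous Fermi gas on $\mathbb Z^3$ with disorder strength $\eta$ and Hartree–Fock coupling $\lambda=O(\eta^2)$. They left open the non-stationary kinetic limit for small $\lambda$ independent of $\eta$. We solve this problem in every dimension $d\ge3$, for pair potentials with sufficiently fast polynomial decay. The limit is a nonlinear Boltzmann equation whose energy shells depend on the solution. We prove that it has a unique global solution, and we prove convergence with a polynomial rate, for arbitrary measurable initial data, up to times $c\,\eta^{-2}\log(1/\eta)$.

## 1. Introduction

### 1.1 The model

Let $d\geq3$, let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ carry the normalized measure $dp$, and put $\langle x\rangle=1+|x|$. For a function $a$ on $\mathbb T^d$, set
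$$\check a(x)=\int e^{ip\cdot x}a(p)\,dp,\qquad \|a\|_{(k)}=\sum_{x\in\mathbb Z^d}\langle x\rangle^k|\check a(x)| .$$
We identify a bounded function $a$ with the operator on $\ell^2(\mathbb Z^d)$ whose kernel is $\check a(x-y)$.

Let $E(p)=2\sum_j\cos p_j$, and let $V$ be multiplication by independent standard Gaussians $\omega_x$. Let $v$ be a real, even pair potential, with $\hat v(p)=\sum_xv(x)e^{-ip\cdot x}$. The direct Hartree term and the value $v(0)$ only add constants to the one-particle Hamiltonian. We therefore drop the direct term and take $v(0)=0$. Put
$$h[f]=E-\lambda\,\hat v*f .$$
The one-particle density matrix in the model of [CR] solves
$$i\partial_t\gamma_t=\big[h[\mu_t]+\eta V,\gamma_t\big],\qquad \mu_t=\mathbb E\gamma_t,\qquad \gamma_0=\mu_0. \tag{1.1}$$
The operator $\mu_t$ is translation invariant, and its symbol $0\le\mu_t(p)\le1$ is the momentum distribution. In Section 2 we check that (1.1) is well posed and is the thermodynamic limit of the finite-volume model.

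### 1.2 Previous results

For $\lambda=0$, Chen and Sasaki [CS] proved that $\mu_{T/\eta^2}$ converges weakly to the solution of the linear Boltzmann equation. They built on work of Spohn [Sp], Erdős–Yau [EY] and Chen [Ch].

For $\lambda\neq0$, the best results I know of are those of Chen and Rodnianski [CR], for $d=3$ and $\hat v,\mu_0\in H^{3/2+\sigma}$:

* If $\lambda=O(\eta^2)$, the same linear equation holds. This is their main theorem.
* If $\eta^2=O(\lambda^{1+\delta})$ and $\lambda\to0$, the distribution does not change on the shorter time scale $\lambda^{-1}$.
* For fixed $\lambda$, they characterize the stationary limits. They assume that such limits exist, that they can be substituted into the fixed point equation, and that the renormalized dispersion satisfies crossing estimates.

They state the derivation of non-stationary limits at fixed small $\lambda$ as an open problem.

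For the non-interacting Anderson model, diffusion is known on longer time scales [ESY, BDH2]. Those results concern a fixed, time-independent dispersion and do not cover (1.1).

### 1.3 New results

Define
$$Q_hf(p)=2\pi\int\delta\big(h(u)-h(p)\big)\big(f(u)-f(p)\big)\,du .$$
A precise definition is given in Section 3. The limiting equation is
$$\partial_TF_T=Q_{h[F_T]}F_T,\qquad F_0=\mu_0. \tag{1.2}$$

**Theorem 1.** *For each $d\ge3$ there are $m\in\mathbb N$ and $\varepsilon_0,c>0$ with the following property. Put $\mathcal K=\{h\text{ real}:\|h-E\|_{(m)}\le\varepsilon_0\}$. Let $0\le\mu_0\le1$ be measurable, let $\bar\mu=\int\mu_0$, and suppose that for some $b<\infty$*
$$|\lambda|\,\|\hat v\|_{(m)}\le b,\qquad b\,\|\mu_0-\bar\mu\|_{L^1}\le\varepsilon_0. \tag{1.3}$$

*(a) Equation (1.2) has a unique solution $F\in C^1([0,\infty);L^2)$ with $0\le F_T\le1$ and $h[F_T]\in\mathcal K$ for all $T$.*

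*(b) There is $C=C(d,b)$ such that for all $\eta\in(0,1]$, $T\ge0$ and $\phi\in C^1(\mathbb T^d)$,*
$$\Big|\int(\mu_{T/\eta^2}-F_T)\,\phi\,dp\Big|\le Ce^{CT}\eta^{c}\,\|\phi\|_{C^1}. \tag{1.4}$$

Note that $\|\mu_0-\bar\mu\|_{L^1}\le2\bar\mu(1-\bar\mu)\le\frac12$. So (1.3) holds for all initial data, including discontinuous Fermi seas, when $|\lambda|\le2\varepsilon_0/\|\hat v\|_{(m)}$. It also holds for arbitrarily large $\lambda$ if the density is low enough or the temperature is high enough.

The error in (1.4) is $O(\eta^{c/2})$ for $T\le\frac{c}{2C}\log\frac1\eta$. Since $0\le\mu_t,F_T\le1$, convergence also holds against every $\phi\in L^1$.

**Corollary 2.** *Assume (1.3), and let $F^{\rm lin}$ solve $\partial_TF^{\rm lin}=Q_EF^{\rm lin}$ with $F_0^{\rm lin}=\mu_0$.*

1. *Estimate (1.4) holds with $F^{\rm lin}$ in place of $F$ and $\eta^c+|\lambda|\|\hat v\|_{(1)}$ in place of $\eta^c$. Thus the linear Boltzmann limit holds whenever $\lambda\to0$, however slowly.*
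2. *This range is optimal. For a nearest-neighbour $v$ and Fermi–Dirac data, the linear limit fails for every small fixed $\lambda\ne0$.*
3. *The solution $F$ is stationary if and only if $\mu_0$ is a function of $h[\mu_0]$. In general, every weak limit point of $F_T$ as $T\to\infty$ is a stationary solution.*

Section 7 also recovers the main theorem of [CR] from ours, for all $v\in\ell^1$. I do not treat large $\lambda$ with general data. The constants $m$ and $c$ are not optimized.

### 1.4 Method

At fixed $\lambda$, the exchange term produces time-dependent phases of size $\eta^{-2}$, so it cannot be treated perturbatively. We prove estimates that are uniform over all time-dependent dispersions in $\mathcal K$. We use a space-time resolvent, in the spirit of Howland [Ho], with damping $M\eta^2$. A large constant $M$ makes the estimates close. By causality, removing the damping costs only a factor $e^{CT}$.

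The use of Gaussian concentration, self-consistent equations and the noncommutative Khintchine inequality in place of Feynman graphs follows Black, Drogin and Hernández [BDH1, BDH2]. The main new steps are the stability estimate (Lemma 4), the decay estimate for time-dependent dispersions (Lemma 6), and a Schatten-norm bootstrap with no logarithmic loss (Proposition 8).

Throughout, $m$ is large and $\varepsilon_0$ is small, depending on $d$. Constants $C$ depend only on $d$ and $b$, and exponents depend only on $d$.

## 2. Preliminaries

A *path* is a map $t\mapsto h_t\in\mathcal K$ that is continuous in $\|\cdot\|_{(1)}$. The set $\mathcal K$ is convex and complete in this norm, so it contains all time averages of paths.

Each $h\in\mathcal K$ has exactly $2^d$ critical points $p^i$, and they are uniformly nondegenerate. Hence
$$\frac1{|\nabla h(p)|}\le C\sum_i\frac1{|p-p^i|},\qquad \Big|\int e^{-i\tau h}a\,dp\Big|\le C\langle\tau\rangle^{-3/2}\|a\|_{C^4}. \tag{2.1}$$
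The second bound is the stationary phase estimate [Hö, Theorems 7.7.1 and 7.7.5].

Call a linear map on $L^\infty(\mathbb T^d)$ *doubly stochastic* if it preserves positivity, constants and integrals. Such a map contracts the $L^1$ norm. If $f$ is the image of $\mu_0$ under such a map, then $0\le f\le1$, and
$$\|h[f]-E\|_{(m)}\le b\|f-\bar\mu\|_{L^1}\le\varepsilon_0,\qquad\text{so that } h[f]\in\mathcal K. \tag{2.2}$$

**Well-posedness of (1.1).** For a path $h$, let $U_{t,s}$ be the unitary propagator of $h_t+\eta V$. It is given by the norm-convergent Dyson series around $e^{-it\eta V}$. Let $U^0_{t,s}=\exp(-i\int_s^th_r\,dr)$.

The map $\mu_0\mapsto\mu_t^h=\mathbb E\,U_{t,0}\mu_0U_{0,t}$ is doubly stochastic. It preserves integrals because $\mathbb E(XY)_{00}=\mathbb E(YX)_{00}$ for bounded translation-covariant random operators. Duhamel's formula gives
$$\|\mu_t^h-\mu_t^{h'}\|_\infty\le2\int_0^t\|h_s-h_s'\|_\infty\,ds. \tag{2.3}$$
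By (2.2), the map $h\mapsto h[\mu^h]$ sends paths to paths. By (2.3), Picard iteration gives a unique global solution of (1.1).

**Finite volume.** Identify $\mathbb Z_L^d=(\mathbb Z/L\mathbb Z)^d$ with a centered box. On this torus $h$ acts as $\sum_u\check h(u)\Theta_u$, where $\Theta_u$ is the periodic shift. Let $U^L$ be the corresponding propagator, built from the same $\omega_x$. Then
$$|U_{t,s}(x,y)-U^L_{t,s}(x,y)|\le C\,(|t-s|+|x|+|y|)/L. \tag{2.4}$$
To see this, regard multiplication by $\chi(x)=(1-4|x|_\infty/L)_+$ as a map $\ell^2(\mathbb Z^d_L)\to\ell^2(\mathbb Z^d)$. It intertwines the potentials exactly, and it intertwines the shifts by $u$ up to an error $C|u|/L$. Duhamel's formula gives $\|U_{t,s}\chi-\chi U^L_{t,s}\|\le C|t-s|/L$, and (2.4) follows.

Now let $\mu^L$ solve (1.1) on $\mathbb Z_L^d$ with the periodized $v$. Assume that $0\le\mu_0^L\le1$ and that $\check\mu^L_0(x)\to\check\mu_0(x)$ for each $x$. For the path $h[\mu_t]$, (2.4) shows that the unit vectors $U^L_{0,t}\delta_x$ converge to $U_{0,t}\delta_x$ entrywise, hence in norm. Duhamel's formula then gives
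$$|\check\mu^L_t(x)-\check\mu_t(x)|\le o(1)+2|\lambda|\int_0^t\sum_y|v(y)|\,|\check\mu_s^L(y)-\check\mu_s(y)|\,ds,$$
where $o(1)$ is bounded and tends to zero for each $(t,x)$. Sum against $|v(x)|$, and apply Gronwall's lemma and dominated convergence. This yields $\check\mu^L_t(x)\to\check\mu_t(x)$, so (1.1) is the thermodynamic limit.

## 3. The kinetic equation

For $h\in\mathcal K$ and $f\in L^1$, let $n_h[f]\in L^1(\mathbb R)$ be the density of the push-forward of $f\,dp$ under $h$. Define
$$Q_hf=2\pi\big(n_h[f]\circ h-(n_h[1]\circ h)f\big).$$
For $\phi\in W^{1,1}\cap L^\infty$, put
$$\|\phi\|_{\mathcal X}=\|\phi\|_\infty+\sup_{p_0}\int\frac{|\nabla\phi(p)|}{|p-p_0|}\,dp .$$
This norm is submultiplicative, and $\|\phi\|_{\mathcal X}\le C\|\phi\|_{C^1}$.

**Lemma 3.** *For $h,h'\in\mathcal K$ we have $\|n_h[1]\|_\infty\le C$, and*
$$\|Q_h\phi\|_{\mathcal X}\le C\|\phi\|_{\mathcal X},\qquad \|(Q_h-Q_{h'})\phi\|_{L^1}\le C\|h-h'\|_{(1)}\|\phi\|_{\mathcal X}.$$

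*Proof.* For a vector field $Y\in W^{1,1}$, integration by parts gives $n_h[Y\cdot\nabla h]'=n_h[\operatorname{div}Y]$. These functions have compact support, so
$$\|n_h[Y\cdot\nabla h]\|_\infty\le\|n_h[Y\cdot\nabla h]'\|_{L^1}\le\|\operatorname{div}Y\|_{L^1}.$$
Apply this to $Y=\phi\nabla h/|\nabla h|^2$ and to $Y=\nabla h/(|\nabla h|\,|p-p_0|)$. Both fields lie in $W^{1,1}$, by (2.1) and the integrability of $|p|^{-2}$ for $d\ge3$. We obtain
$$\|n_h[\phi]\|_\infty\le\|n_h[\phi]'\|_{L^1}\le C\|\phi\|_{\mathcal X},\qquad \Big\|n_h\Big[\frac{|\nabla h|}{|\cdot-p_0|}\Big]\Big\|_\infty\le C. \tag{3.1}$$
It follows that $\|g\circ h\|_{L^1}\le C\|g\|_{L^1}$ for $g\in L^1(\mathbb R)$. For $g\in W^{1,1}(\mathbb R)$ it also follows that
$$\|g\circ h\|_{\mathcal X}\le C\|g'\|_{L^1},\qquad \|g\circ h-g\circ h'\|_{L^1}\le C\|h-h'\|_\infty\|g'\|_{L^1}. \tag{3.2}$$
For the last bound, differentiate along $h^s=h+s(h'-h)\in\mathcal K$. The bound on $\|Q_h\phi\|_{\mathcal X}$ follows from (3.1) and (3.2).

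Next, testing against smooth functions shows that
$$n_{h'}[\phi]-n_h[\phi]=-\int_0^1n_{h^s}[(h'-h)\phi]'\,ds .$$
By (3.1), this has $L^1$ norm at most $C\|h-h'\|_{(1)}\|\phi\|_{\mathcal X}$. Combining this with (3.2), for $\phi$ and for the constant $1$, proves the last claim. ∎

We can write $Q_h=2\pi(n_h[1]\circ h)(\Pi_h-1)$, where $\Pi_h$ is conditional expectation given $h$. Hence:

* $Q_h$ is self-adjoint on $L^2$, with $-C\le Q_h\le0$, and it is bounded on $L^\infty$.
* The kernel of $Q_h$ consists of the functions of $h$.
* $Q_h+C$ preserves positivity.

By Lemma 3 and density, $h\mapsto Q_h$ is strongly continuous on $L^2$. So for any path, the linear equation $\partial_Tf=Q_{h_T}f$ is solved by a Dyson series, and its solution map is doubly stochastic.

For smooth $\phi$ and bounded $f$, Plancherel's theorem gives
$$\int\phi\,Q_hf=\int_{\mathbb R}d\tau\iint e^{i\tau(h(u)-h(p))}\big(\phi(p)-\phi(u)\big)f(u)\,dp\,du. \tag{3.3}$$
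By (2.1), the inner double integral is at most $C\langle\tau\rangle^{-3/2}\|\phi\|_{C^4}\|f\|_\infty$ in modulus.

Let $\mathcal B$ be the $L^2$-closure of $\{\|\phi\|_{\mathcal X}\le1\}$, and put $\|f\|_*=\sup_{\phi\in\mathcal B}|\int f\phi|$. Since $|\check f(x)|\le C\langle x\rangle\|f\|_*$, we have
$$\|h[f]-h[f']\|_{(1)}\le Cb\,\|f-f'\|_*. \tag{3.4}$$
Every $\phi\in\mathcal B$ satisfies $\|\phi(\cdot+k)-\phi\|_{L^2}^2\le C|k|$. Averaging over $|k|\le1/R$ gives $\sum_{|x|>R}|\check\phi(x)|^2\le C/R$. Therefore, for $R\ge1$,
$$\|f\|_*\le\sum_{|x|\le R}|\check f(x)|+CR^{-1/2}\|f\|_{L^2}. \tag{3.5}$$

**Lemma 4 (stability).** *Let $h,h'$ be paths. Let $f,f'$ be locally Lipschitz in time with values in $L^2$, with $f_0=f_0'$ and $0\le f'\le1$. Suppose that $\partial_Tf=Q_{h_T}f+r_T$ and $\partial_Tf'=Q_{h'_T}f'$. Then*
$$\|f_T-f_T'\|_*\le C\int_0^Te^{C(T-S)}\big(\|h_S-h_S'\|_{(1)}+\|r_S\|_*\big)\,dS .$$

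*Proof.* Given $\phi\in\mathcal B$, solve $\partial_S\phi_S=-Q_{h_S}\phi_S$ with $\phi_T=\phi$. The set $\mathcal B$ is closed and convex, and $Q_h\mathcal B\subset C\mathcal B$ by Lemma 3. The Dyson series therefore gives $\phi_S\in e^{C(T-S)}\mathcal B$. By the symmetry of $Q_h$,
$$\int(f_T-f'_T)\phi=\int_0^T\!\!\int\Big(f_S'\,(Q_{h_S}-Q_{h_S'})\phi_S+r_S\phi_S\Big)dp\,dS .$$
The last bound of Lemma 3 extends to $\mathcal B$ by continuity, and the claim follows. ∎

**Proof of Theorem 1(a).** For a path $h$, let $F^h$ solve the linear equation with initial datum $\mu_0$. By (2.2), the map $h\mapsto h[F^h]$ sends paths to paths. By Lemma 4 and (3.4),
$$\|h[F^h_T]-h[F_T^{h'}]\|_{(1)}\le C\int_0^Te^{C(T-S)}\|h_S-h'_S\|_{(1)}\,dS .$$
Picard iteration gives a unique fixed point on every bounded time interval. ∎

## 4. Decay of the free propagator

On $\mathbb Z^3$, caustics make $\sup_x|e^{-itE}(x,0)|$ decay only like $t^{-1}$, which is not integrable. In our setting the caustics also move with time. We control them with the following lemma. Here $\sigma_2$ denotes the second largest singular value.

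**Lemma 5.** *Let $\alpha=2^{-d-1}$. For $h\in\mathcal K$, $w\in\mathbb R^d$ and $\rho,\delta\in(0,1]$,*
$$\big|\{|\nabla h-w|\le\delta,\ \sigma_2(\nabla^2h)\le\delta\}\big|\le C\delta^{2+\alpha}, \tag{4.1}$$
$$\big|\{|\nabla h-w|\le\rho,\ \sigma_2(\nabla^2h)\ge\delta\}\big|\le C\delta^{-2d-4}\rho^{2+\alpha}. \tag{4.2}$$

*Proof.* **Step 1.** We show that the projection of $\{|\nabla h-w|\le\rho\}$ onto each coordinate axis has measure at most $C\rho^\alpha$.

Put $n=2^d$ and $N=2dn$. Let $\mathcal P$ be the algebra of real polynomials in $\xi\in\mathbb R^d$ modulo terms of degree at least $N$. Let $\mathcal P_0$ be the span of the $n$ square-free monomials. Given $p_0$, let $y_j\in\mathcal P$ be the Taylor polynomial of $\partial_jh(p_0+\xi)-\partial_jh(p_0)$. Consider the linear map
$$\mathcal P^d\times\mathcal P_0\to\mathcal P,\qquad(g_1,\dots,g_d,g_0)\mapsto\sum_{j=1}^dg_jy_j+g_0 .$$
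For $h=E$, each $y_j$ is a unit times $\xi_j$ or $\xi_j^2$, so the map is onto. By compactness in $p_0$, and since $\varepsilon_0$ is small, it has a right inverse of norm at most $C$ for all $p_0$ and all $h\in\mathcal K$.

Fix $k$. The polynomials in $\xi_k$ of degree at most $n$ form a space of dimension $n+1$. So one of them, say $P$, has largest coefficient of modulus $1$ and is sent by the right inverse to a tuple with $g_0=0$. By Taylor's theorem,
$$|P(\xi_k)|\le C\big(|\nabla h(p_0+\xi)-\nabla h(p_0)|+|\xi|^N\big)\qquad(|\xi|_\infty\le1).$$

Cover $\mathbb T^d$ by $C\rho^{-1/(2n)}$ cubes of side $\rho^{1/N}$. In each cube that meets the set, choose $p_0$ in the set. All points of the set in that cube then satisfy $|P(\xi_k)|\le C\rho$. By the Remez inequality, this confines $\xi_k$ to a set of measure $C\rho^{1/n}$. Summing over the cubes gives $C\rho^{1/(2n)}=C\rho^\alpha$.

**Step 2: proof of (4.1).** We may assume that $\delta$ is small. Define $\Psi(y,z)=\operatorname{sgn}(z)\min(y^2/|z|,|z|)$, with $\Psi(y,0)=0$. This function is Lipschitz, and $|\Psi(y,z)|\le|y|$.

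Let $H'=\pm uu^{\mathsf T}$, and choose $k$ with $|u_k|$ maximal. Then $H'_{jj}=\Psi(H'_{jk},H'_{kk})$ for all $j$. If $H=\nabla^2h(p)$ has $\sigma_2(H)\le\delta$, then $H$ is within $\delta$ of such a matrix. So for some $k$,
$$|H_{jj}-\Psi(H_{jk},H_{kk})|\le C\delta\qquad\text{for all }j\ne k.$$

Fix $k$ and $p_k$. These conditions take the form $|2\cos p_j-g_j(p)|\le C\delta$. Here each $g_j$ has size and Lipschitz constant at most $C\varepsilon_0$ in the remaining variables. The solutions therefore lie in the $2^{d-1}$ boxes where $|\cos p_j|\le\frac12$ for all $j\neq k$.

Two solutions $p,p'$ in the same box satisfy $|p-p'|\le C\delta+C\varepsilon_0|p-p'|$, so $|p-p'|\le C\delta$. The slice thus has measure at most $C\delta^{d-1}\le C\delta^2$. Integrating in $p_k$ and using Step 1 gives (4.1).

**Step 3: proof of (4.2).** Where $\sigma_2\ge\delta$, some $2\times2$ minor of the Hessian has modulus at least $c\delta^2$. Cover $\mathbb T^d$ by $C\delta^{-2d}$ cubes of side $c'\delta^2$, with $c'$ small.

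On each cube that meets the set, there are indices $i\neq j$ such that $|\nabla h(p)-\nabla h(p')|\ge c\delta^2|p-p'|$ whenever $p$ and $p'$ differ only in those two coordinates. The corresponding two-dimensional slices of the set have area at most $C\rho^2\delta^{-4}$. Since $d\ge3$, we can apply Step 1 to a third coordinate. This gives (4.2). ∎

**Lemma 6.** *There is $\beta\in(0,1]$ such that, for every piecewise continuous $t\mapsto h_t\in\mathcal K$, the operator on $L^2(dt)$ with kernel $1_{t>s}U^0_{t,s}(x,0)$ has norm at most $C\langle x\rangle^{-\beta}$.*

*Proof.* Take the dyadic Whitney decomposition of $\{t>s\}$ into squares $I\times J$ of side $R\in2^{\mathbb Z}$, on which $R\le t-s\le4R$. At each scale, every interval occurs in boundedly many squares. So the norm at that scale is at most $C$ times the largest norm of a single block.

A block has norm at most $R$. One integration by parts in $p$ also gives the bound $CR^2/|x|$. It therefore suffices to prove a bound $CR^{-\beta_0}$ for large $R$, uniformly in $x$. Summing over $R$ then gives the lemma with $\beta=\beta_0/(2+\beta_0)$.

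Put $\tau=t-s$, $\bar h=\tau^{-1}\int_s^th_r\,dr\in\mathcal K$ and $w=x/\tau$. Then
$$U^0_{t,s}(x,0)=\int e^{i\tau(w\cdot p-\bar h(p))}\,dp .$$
If $|x|\ge C_1R$ with $C_1$ large, two integrations by parts bound this by $CR^{-2}$, which suffices. So assume $|x|\le C_1R$.

Let $\epsilon=\alpha/(8d+28)$ and $\rho=R^{-1/2+\epsilon}$. Choose $\delta\in[R^{-\epsilon},2R^{-\epsilon}]$ with $1/\delta\in\mathbb N$. Cut $I\times J$ into $\delta^{-2}$ equal subsquares. On each subsquare, $w$ varies by $O(\delta)$, and $\bar h$ varies by $O(\delta)$ in $C^2$.

Let $\{\chi_\nu\}$ be a smooth nonnegative partition of unity on $\mathbb T^d$ at scale $\delta$. Call $\nu$ *bad* for a subsquare if, for some $(t,s)$ in that subsquare and some $p\in\operatorname{supp}\chi_\nu$,
$$|\nabla\bar h(p)-w|\le\delta\quad\text{and}\quad\sigma_2(\nabla^2\bar h(p))\le\delta .$$
Otherwise call $\nu$ *good*.

*Good indices.* Insert the sum of the good $\chi_\nu$ into the integral, and split it with a smooth cutoff to $|\nabla\bar h-w|\le\rho$. On the support of the inner part we have $\sigma_2>\delta$. By (4.2), that part is at most
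$$C\delta^{-2d-4}\rho^{2+\alpha}\le CR^{-1-\alpha/4}.$$
In the outer part, each integration by parts gains a factor $C/(R\rho^2)=CR^{-2\epsilon}$. After $\lceil1/\epsilon\rceil$ steps, that part is $O(R^{-2})$. The good indices thus contribute at most $CR^{-\alpha/4}$ to the norm of the block.

*Bad indices.* Fix a reference point $(t,s)$ in the subsquare. If $\nu$ is bad, both inequalities hold at this reference point on all of $\operatorname{supp}\chi_\nu$, with $C\delta$ in place of $\delta$. By (4.1), each subsquare has at most $C\delta^{2+\alpha-d}$ bad indices.

If $\nu$ is bad, the condition on $\sigma_2$ forces some $|\cos p_j|$ to be small on $\operatorname{supp}\chi_\nu$. Hence $|\partial_jh|\ge1$ there for every $h\in\mathcal K$. Define $\Gamma:L^2(dt)\to L^2(dp)$ by
$$\Gamma g(p)=\chi_\nu(p)^{1/2}\int e^{i\int_0^sh_r(p)dr}g(s)\,ds.$$
Two integrations by parts in $p_j$ bound the kernel of $\Gamma^*\Gamma$ by $C\delta^d\langle\delta(t-s)\rangle^{-2}$. Schur's test gives $\|\Gamma\|^2\le C\delta^{d-1}$.

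The contribution of $\nu$ to a subsquare is a restriction of $\Gamma^*e^{ip\cdot x}\Gamma$. So the bad part of each subsquare has norm at most $C\delta^{1+\alpha}$. The subsquares form a $\delta^{-1}\times\delta^{-1}$ array, and the bad part of the block has norm at most $C\delta^\alpha$. ∎

## 5. A local law for the space-time resolvent

Fix a path $h$ and a time $t_*\le\eta^{-3}$. Put $\kappa=M\eta^2$, where $M=M(d)$ is a large constant chosen below. Until $M$ is chosen, constants do not depend on it. We take $\eta$ small, so that in particular $\kappa\le1$.

### 5.1 Definitions

On $L^2([0,t_*])\otimes\ell^2$, over either $\mathbb Z^d$ or $\mathbb Z_L^d$, define
$$(Gf)(t)=\int_0^te^{-\kappa(t-s)}U_{t,s}f(s)\,ds .$$
Thus $G=(\partial_t+\kappa+ih_t+i\eta V)^{-1}$ with zero initial condition. Define $G^0$ in the same way from $U^0$. The spatial entries $G_{xy}$ are operators on $L^2([0,t_*])$. In this section, $\|\cdot\|$ is the operator norm and $\|\cdot\|_r$ is the Schatten $r$-norm.

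For $u=Gf$ we have the energy identity
$$\tfrac12\|u(t)\|^2+\kappa\int_0^t\|u\|^2=\operatorname{Re}\int_0^t\langle u,f\rangle. \tag{5.1}$$
Together with its analogue for the backward equation, it gives $\kappa G^*G\le\operatorname{Re}G$ and $\kappa GG^*\le\operatorname{Re}G$. In particular,
$$\|G\|\le\frac1\kappa,\qquad\Big\|\sum_zG_{xz}G_{xz}^*\Big\|\le\frac{\|G_{xx}\|}\kappa,\qquad\Big\|\sum_zG_{zx}^*G_{zx}\Big\|\le\frac{\|G_{xx}\|}{\kappa}. \tag{5.2}$$

Let $\Sigma=G^0_{00}$, always computed on $\mathbb Z^d$, and let it act on the time variable only. Then $\operatorname{Re}\Sigma\ge0$, and $\|\Sigma\|\le C$ by (2.1). On either lattice, define
$$A=(\partial_t+\kappa+ih_t+\eta^2\Sigma)^{-1}=\sum_{n\ge0}(-\eta^2)^nG^0(\Sigma G^0)^n .$$
The series converges for large $M$. Since $\operatorname{Re}\Sigma\ge0$, the operator $A$ also satisfies (5.2).

**Lemma 7.** *On $\mathbb Z^d$, for $M$ large,*
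$$\|A_{x0}\|\le C\langle x\rangle^{-\beta},\qquad\|A_{x0}-G^0_{x0}\|\le C\eta\langle x\rangle^4 .$$
*On $\mathbb Z^d_L$ with $L\ge\eta^{-10}$, the entry $A_{x0}$ differs from its value on $\mathbb Z^d$ by at most $C\eta$ in norm.*

*Proof.* The $n$-th term of $A_{x0}$ has kernel
$$(-\eta^2)^ne^{-\kappa(t-s)}\int_{s<s_1<t_1<\dots<s_n<t_n<t}\ \prod_jU^0_{t_j,s_j}(0,0)\ \Big(\int e^{ip\cdot x-i\int_Wh_r(p)dr}dp\Big)\prod_jds_j\,dt_j,$$
where $W=[s,t]\setminus\bigcup_j[s_j,t_j]$.

Put $u=|W|$. By (2.1), the $p$-integral is at most $C\langle x\rangle^4u^{-3/2}$. For $n\ge1$, Schur's test bounds the $n$-th term by
$$C\langle x\rangle^4(C\eta^2)^n\int_0^\infty\frac{u^{n-3/2}}{n!}e^{-\kappa u}\,du\le C\langle x\rangle^4(C/M)^n\kappa^{1/2}.$$
Summing over $n\geq 1$ proves the second estimate.

For the first estimate, omit the factor $e^{-\kappa(t-s)}$ for the moment, and restrict to a time interval of length $k\eta^{-2}$. Fix the $s_j$ and $t_j$. As a kernel in $s<s_1$ and $t>t_n$, the $p$-integral is a translated restriction of the kernel in Lemma 6. The relevant path is obtained by deleting the intervals $[s_j,t_j]$ and closing the gaps.

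Integrating over the $s_j,t_j$ bounds the $n$-th term by $C\langle x\rangle^{-\beta}(Ck)^n/n!$. The undamped sum therefore has norm at most $Ce^{Ck}\langle x\rangle^{-\beta}$.

Now cut time into intervals of length $\eta^{-2}$ and restore the damping. On a block $k\ge1$ steps below the diagonal, the damping factorizes and gains $e^{-M(k-1)}$. On a diagonal block it does not increase the norm, because $e^{-\kappa|t-s|}$ is an average of the functions $e^{i\xi t}e^{-i\xi s}$. For large $M$ the sum over $k$ converges, uniformly in $M$.

Finally, consider the symbol $A(p)=(\partial_t+\kappa+ih_t(p)+\eta^2\Sigma)^{-1}$. Its derivatives of order $d+1$ have norm at most $C\kappa^{-d-2}$. Hence $\|A_{x0}\|\le C\kappa^{-d-2}|x|^{-d-1}$. The torus entry equals $\sum_{k\in\mathbb Z^d}A_{x+kL,0}$, and the last claim follows. ∎

### 5.2 The local law

Put $\theta=\eta^{\beta/d}$ and $L=\lceil\eta^{-10}\rceil$. In this subsection we work on $\mathbb Z^d_L$, and we set
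$$D=G-A,\qquad\Lambda=\max_{x,y}\|D_{xy}\| .$$

**Proposition 8.** *There is $M=M(d)$ such that $\mathbb E\Lambda^2\le C\theta$ for all small $\eta$, all paths and all $t_*\le\eta^{-3}$.*

We use two standard facts about a standard Gaussian vector $\omega$. Write $\partial_z=\partial/\partial\omega_z$.

First, if $Z(\omega)$ is $a$-Lipschitz, then $\mathbb P(Z\ge\operatorname{med}Z+s)\le e^{-s^2/(2a^2)}$ for $s>0$; see [Le].

Second, let $q\ge2$, and let $X(\omega)$ be a smooth function with values in the Schatten $q$-class, bounded together with its first derivatives. Then
$$\mathbb E\|X-\mathbb EX\|_q^q\le C_q\,\mathbb E\Big(\Big\|\sum_z\partial_zX(\partial_zX)^*\Big\|_{q/2}^{q/2}+\Big\|\sum_z(\partial_zX)^*\partial_zX\Big\|_{q/2}^{q/2}\Big). \tag{5.3}$$
Indeed, the Maurey–Pisier inequality [Pi] bounds the left side by $(\pi/2)^q\,\mathbb E\|\sum_z\omega'_z\partial_zX\|_q^q$, where $\omega'$ is an independent copy of $\omega$. The noncommutative Khintchine inequality [LP] then gives (5.3). This combination is pointed out in [HT], where it is credited to van Handel.

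Call a block operator $X$ *$K$-regular*, with $K\geq1$, if for all $x,y$
$$\|X\|\le\frac1\kappa,\qquad\|X_{xy}\|\le K,\qquad\Big\|\sum_zX_{xz}X_{xz}^*\Big\|\le\frac K\kappa,\qquad\Big\|\sum_zX_{zx}^*X_{zx}\Big\|\le\frac K\kappa .$$
This property is preserved under adjoints. By Lemma 7 and (5.2), there is $K=K(d)$ such that $A$ is $K$-regular, and $G$ is $K$-regular on the event $\{\Lambda\le1\}$.

**Lemma 9.** *Let $X,Y$ be $K$-regular, let $B=\operatorname{diag}(B_z)$ be block diagonal, and let $2\le r<\infty$. Put $\mathsf b=(K/\kappa)^r\sum_z\|B_z\|_r^r$. Then*
$$\|(XBY)_{xy}\|\le(K/\kappa)\max_z\|B_z\|, \tag{5.4}$$
*and*
$$\text{(a) }\sum_x\|(XBY)_{xx}\|_r^r\le\mathsf b,\qquad\text{(b) }\|(XBY)_{xx}\|_r^r\le K\kappa\,\mathsf b,\qquad\text{(c) }\sum_{x,y}\|(XBY)_{xy}\|_r^r\le\kappa^{-1}\mathsf b .$$

*Proof.* The entry $(XBY)_{xy}$ is the product of a row of $X$, the operator $B$, and a column of $Y$. This gives (5.4), which is the endpoint $r=\infty$ for all three linear maps of $B$. By complex interpolation of Schatten classes, it suffices to prove one other endpoint for each map.

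For (a), take $r=1$. Factor $B_z=B'B''$ with $\|B'\|_2^2=\|B''\|_2^2=\|B_z\|_1$. Then
$$\sum_x\|X_{xz}B_zY_{zx}\|_1\le\Big(\sum_x\|X_{xz}B'\|_2^2\Big)^{1/2}\Big(\sum_x\|B''Y_{zx}\|_2^2\Big)^{1/2}\le\frac K\kappa\|B_z\|_1 .$$

For (b), take $r=1$ and use $\|(XBY)_{xx}\|_1\le K^2\sum_z\|B_z\|_1$.

For (c), take $r=2$ and use $\|XBY\|_2^2\le\kappa^{-2}\|XB\|_2^2\le K\kappa^{-3}\sum_z\|B_z\|_2^2$. ∎

*Proof of Proposition 8.* For $q\ge4$, define a norm on random block operators by
$$\mathcal N(X)^q=\mathbb E\Big[\sum_{x,y}\|X_{xy}\|_q^q+\kappa^{-1}\sum_x\|X_{xx}\|_q^q\Big].$$
The number of sites and the Hilbert–Schmidt norms of $G$ and $A$ are deterministically at most $\eta^{-C}$. In particular $\mathcal N(D)<\infty$. We write $\mathrm{Err}$ for any quantity bounded by
$$C_q\big(\eta^{-C}\theta^{q-2}+\eta^{-Cq}\,\mathbb P(\Lambda>1)\big),$$
where $C$ is independent of $q$. In Steps 1 and 2, the event $\{\Lambda>1\}$ contributes only $\mathrm{Err}$.

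**Step 1: fluctuations.** We have $\partial_zG_{xy}=-i\eta G_{xz}G_{zy}$. Substituting $G_{zy}=D_{zy}+A_{zy}$ gives
$$\sum_z\partial_zG_{xy}(\partial_zG_{xy})^*\le2\eta^2(GB^yG^*)_{xx}+2W_{xy}, \tag{5.5}$$
where
$$B^y=\operatorname{diag}_z(D_{zy}D_{zy}^*),\qquad W_{xy}=\eta^2\sum_zG_{xz}A_{zy}A_{zy}^*G_{xz}^* .$$

Assume $\Lambda\le1$. The sites with $|z-y|\le\eta^{-1/d}$ contribute at most $C\eta$ to $\|W_{xy}\|$. At all other sites, $\|A_{zy}\|\le C\theta$ by Lemma 7. So (5.4) gives
$$\|W_{xy}\|\le C\theta^2,\qquad\|W_{xy}\|_{q/2}^{q/2}\le\|W_{xy}\|^{q/2-1}\|W_{xy}\|_1\le C_q\eta^{-C}\theta^{q-2}. \tag{5.6}$$
Parts (a) and (b) of Lemma 9, with $r=q/2$, give
$$\sum_{x,y}\|(GB^yG^*)_{xx}\|_{q/2}^{q/2}+\kappa^{-1}\sum_x\|(GB^xG^*)_{xx}\|_{q/2}^{q/2}\le(1+K)\Big(\frac K\kappa\Big)^{q/2}\sum_{z,y}\|D_{zy}\|_q^q .$$
The second term of (5.3) is handled in the same way, with $G^*,A^*,D^*$ in place of $G,A,D$. Since $\eta^2/\kappa=1/M$, we conclude that
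$$\mathcal N(G-\mathbb EG)^q\le C_qM^{-q/2}\mathcal N(D)^q+\mathrm{Err}. \tag{5.7}$$

**Step 2: the mean.** Apply Gaussian integration by parts to $G=G^0-i\eta G^0VG$. This gives
$$\mathbb EG=G^0-\eta^2G^0\,\mathbb E[\operatorname{diag}(G_{zz})G].$$
Since $A=(1+\eta^2G^0\Sigma)^{-1}G^0$, it follows that
$$\mathbb EG-A=-\eta^2\,\mathbb E\big[A\operatorname{diag}(D_{zz})G\big]-\eta^2\,\mathbb E\big[A(A_{00}-\Sigma)G\big].$$
By Jensen's inequality, $\mathcal N(\mathbb EX)\le\mathcal N(X)$. We bound the first term by parts (a) and (c) of Lemma 9 with $r=q$.

For the second term, Lemma 7 gives $\|A_{00}-\Sigma\|\le C\eta$. On $\{\Lambda\le1\}$, the entries of $\eta^2A(A_{00}-\Sigma)G$ therefore have norm at most $C\eta\le C\theta$, by (5.4). Since $\|X\|_q^q\le\|X\|^{q-2}\|X\|_2^2$, they contribute only $\mathrm{Err}$. Thus
$$\mathcal N(\mathbb EG-A)^q\le C_qM^{-q}\mathcal N(D)^q+\mathrm{Err}. \tag{5.8}$$

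Now fix $q=q(d)$ so large that $\eta^{-C}\theta^{q-2}\le\theta^{q/2}$. Then fix $M=M(d)$ so large that the terms $\mathcal N(D)^q$ in (5.7) and (5.8) can be absorbed. We obtain
$$\mathbb E\Lambda^q\le\mathcal N(D)^q\le C\theta^{q/2}+C\eta^{-Cq}\,\mathbb P(\Lambda>1). \tag{5.9}$$

**Step 3: the exceptional event.** Let $\xi$ be a unit vector, and assume $\Lambda\le1$. By (5.4), (5.5) and (5.6),
$$\Big\|\sum_z\xi_z\partial_zG_{xy}\Big\|\le\Big\|\sum_z\partial_zG_{xy}(\partial_zG_{xy})^*\Big\|^{1/2}\le C(\Lambda+\theta).$$
So the Lipschitz function $\Lambda(\omega)$ satisfies $|\nabla\Lambda|\le C(\Lambda+\theta)$ almost everywhere on $\{\Lambda<1\}$. It follows that
$$Z=\log\big(\theta+\min(\Lambda,1)\big)$$
is globally $C$-Lipschitz.

Suppose that $\mathbb E\Lambda\le\frac12\theta^{1/4}$. By Markov's inequality, $Z$ has a median at most $\log(2\theta^{1/4})$. Gaussian concentration then gives
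$$\mathbb P(\Lambda>1)\le\mathbb P(Z\ge0)\le e^{-c\log^2(1/\eta)}.$$
This is smaller than every power of $\eta$. By (5.9), for small $\eta$,
$$\mathbb E\Lambda\le\tfrac12\theta^{1/4}\quad\Longrightarrow\quad(\mathbb E\Lambda^q)^{1/q}\le C\theta^{1/2}\le\tfrac14\theta^{1/4}. \tag{5.10}$$

By causality, the kernel of $D$ does not depend on $t_*$, and it is bounded on bounded time intervals. Hence $\mathbb E\Lambda$ is continuous in $t_*$ and vanishes at $t_*=0$. By (5.10) it never reaches $\frac12\theta^{1/4}$ for $t_*\le\eta^{-3}$. So the conclusion of (5.10) holds on this whole range. ∎

### 5.3 Consequences for the propagator

We return to $\mathbb Z^d$. Define
$$\mathcal S_t=\sup_{\|\psi\|=1}\int_0^t|\langle\psi,U_{t,s}\delta_0\rangle|^2\,ds .$$

**Proposition 10.** *For every path, all small $\eta$, and $0\le t\le\eta^{-3}-1$,*
$$\mathbb E\mathcal S_t\le Ce^{2\kappa t},\qquad\mathbb E\int_0^t|U_{t,s}(x,0)-U^0_{t,s}(x,0)|^2\,ds\le Ce^{2\kappa t}\langle x\rangle^8\theta^{2/3}.$$

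*Proof.* Take $t_*=\eta^{-3}$. For $|x|\le\eta^{-1}$, (2.4) shows that the entries $G_{x0}$ on the two lattices differ by at most $Ct_*^2/L\le C\eta$ in norm. Lemma 7 and Proposition 8 then give
$$\mathbb E\|G_{x0}-G^0_{x0}\|^2\le C\langle x\rangle^8\theta. \tag{5.11}$$
For $|x|>\eta^{-1}$, the same bound follows from $\|G\|,\|G^0\|\le\kappa^{-1}$. In particular $\mathbb E\|G_{00}\|^2\le C$.

Apply (5.1) with $f=g(s)\delta_0$, where $g$ is supported in $[0,t]$. This gives $\|u(t)\|^2\le2\|G_{00}\|\,\|g\|_{L^2}^2$. By duality, as in Kato's smoothing argument [Ka],
$$\mathcal S_t\le2e^{2\kappa t}\|G_{00}\|. \tag{5.12}$$
This proves the first claim. The same inequality holds for $U^0$ and $G^0$.

Put $k(t,s)=U_{t,s}(x,0)-U^0_{t,s}(x,0)$. We have
$$\partial_tU_{t,s}(x,0)=-i\langle(h_t+\eta V)\delta_x,U_{t,s}\delta_0\rangle.$$
So (5.12) gives, for $t'\in[t,t+1]$,
$$\|\partial_{t'}k(t',\cdot)\|_{L^2(0,t)}\le Ce^{\kappa t}(1+|\omega_x|)(1+\|G_{00}\|)^{1/2}.$$
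Compare $k(t,\cdot)$ with its average over $t'\in[t,t+\epsilon]$, where $\epsilon\le1$. The average is controlled by the operator norm of the kernel $k$. We obtain
$$\|k(t,\cdot)\|_{L^2(0,t)}\le Ce^{\kappa t}\Big(\epsilon^{-1/2}\|G_{x0}-G^0_{x0}\|+\epsilon(1+|\omega_x|)(1+\|G_{00}\|)^{1/2}\Big).$$
Choose $\epsilon=\theta^{1/3}$, square, and apply (5.11). ∎

## 6. Proof of Theorem 1(b)

The left side of (1.4) is at most $\|\phi\|_\infty$. We may therefore assume that $\eta$ is small and $T\le\log(1/\eta)$. The self-consistent dispersion $h_t=h[\mu_t]$ is a deterministic path, so Proposition 10 applies to it. Write $t=T/\eta^2$, and define
$$f_T=\mu_{T/\eta^2},\qquad r_T=\partial_Tf_T-Q_{h[f_T]}f_T .$$
We show that $r_T$ is small and then apply Lemma 4.

**An exact equation.** Since $[h_t,\mu_t]=0$,
$$\partial_t\check\mu_t(x)=-i\eta\,\mathbb E\big[(\omega_x-\omega_0)\gamma_t(x,0)\big].$$
In particular $|\partial_t\check\mu_t(x)|\le2\eta$, and hence
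$$\|h_t-h_s\|_\infty\le2b\eta|t-s|. \tag{6.1}$$
Let $P_z$ be the projection onto $\delta_z$. Duhamel's formula gives
$$\partial_z\gamma_t=-i\eta\int_0^t[U_{t,s}P_zU_{s,t},\gamma_t]\,ds .$$
For fixed $t$, put
$$\psi_s=U_{t,s}\delta_0,\qquad J_s(y,z)=\mathbb E\big[\psi_s(y)\,\overline{(\gamma_t\psi_s)(z)}\big].$$
Gaussian integration by parts and translation covariance give
$$\eta^{-2}\partial_t\check\mu_t(x)=\int_0^t\Big(J_s(x,0)-J_s(0,-x)+\overline{J_s(-x,0)}-\overline{J_s(0,x)}\Big)ds. \tag{6.2}$$

**An $L^2$ bound.** Sum any of the four terms against a unit vector in $\ell^2_x$. The result has the form $\mathbb E\int_0^t\langle\xi,\psi_s\rangle\overline{\langle\xi',\psi_s\rangle}\,ds$. The vectors $\xi,\xi'$ may be random, but they do not depend on $s$ and have norm at most $1$. Each term is therefore at most $\mathbb E\mathcal S_t$ in modulus.

So $f$ is locally Lipschitz with values in $L^2$, and
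$$\|r_T\|_{L^2}\le Ce^{CT}. \tag{6.3}$$

**Long times.** Let $\ell=\eta^{-1/4}$, and assume $t\ge\ell$. By Cauchy–Schwarz, Proposition 10 and (2.1),
$$\int_0^{t-\ell}|J_s(y,z)|\,ds\le(\mathbb E\mathcal S_t)^{1/2}\Big(\mathbb E\int_0^{t-\ell}|\psi_s(y)|^2ds\Big)^{1/2}\le Ce^{CT}\langle y\rangle^4\big(\theta^{1/3}+\ell^{-1}\big).$$

**Short times.** Let $\tau=t-s\le\ell$. For a deterministic vector $\xi$ we have $\mathbb E\|V\xi\|^2=\|\xi\|^2$. Duhamel's formula and (6.1) therefore give
$$\mathbb E\|\psi_s-e^{-i\tau h_t}\delta_0\|\le\int_s^t\mathbb E\big\|(h_{t'}-h_t+\eta V)e^{-i(t'-s)h_t}\delta_0\big\|\,dt'\le C\eta\ell^2 .$$
The vector $e^{-i\tau h_t}\delta_0$ is deterministic, and $\mathbb E\gamma_t=\mu_t$. Hence
$$J_s(y,z)=\iint e^{ip\cdot y-iu\cdot z}e^{i\tau(h_t(u)-h_t(p))}\mu_t(u)\,dp\,du+O(\eta\ell^2).$$

Insert this in (6.2). The first two terms give the integrand of (3.3) at $\tau$, with $\phi=e^{ip\cdot x}$, $h=h_t$ and $f=\mu_t$. The last two terms give the same integrand at $-\tau$. The total error is $O(\eta\ell^3)$. The missing range $|\tau|>\ell$ in (3.3) contributes at most $C\langle x\rangle^4\ell^{-1/2}$.

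**Conclusion.** We have shown that, for some $c_1=c_1(d)>0$,
$$|\check r_T(x)|\le Ce^{CT}\langle x\rangle^4\eta^{c_1}\qquad(T\ge\eta^2\ell).$$
Apply (3.5) with $R=\eta^{-c_1/(d+5)}$, and use (6.3). This gives $\|r_T\|_*\le Ce^{CT}\eta^c$ for $T\ge\eta^2\ell$, with $c=c(d)\in(0,1)$. On the initial interval, which has length $\eta^{7/4}$, (6.3) gives $\|r_T\|_*\le C$.

Lemma 4 and (3.4) now yield
$$\|f_T-F_T\|_*\le Ce^{CT}\eta^c+C\int_0^Te^{C(T-S)}\|f_S-F_S\|_*\,dS .$$
By Gronwall's lemma, $\|f_T-F_T\|_*\le Ce^{CT}\eta^c$ with a larger $C$. Since $\|\phi\|_{\mathcal X}\le C\|\phi\|_{C^1}$, this proves (1.4). ∎

## 7. Consequences

**Proof of Corollary 2.**

*Part 1.* We have $\|h[F_T]-E\|_{(1)}\le|\lambda|\|\hat v\|_{(1)}$. Apply Lemma 4 to $F$ and $F^{\rm lin}$, and combine the result with (1.4).

*Part 2.* Let $v$ be the indicator function of $\{\pm e_1\}$, and let $\mu_0=(1+e^{E})^{-1}$. Then $F_T^{\rm lin}=\mu_0$ for all $T$. On the other hand,
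$$h[\mu_0]=E-2\lambda a\cos p_1,\qquad a=\frac1{2d}\int E\mu_0\,dp<0 .$$
For $\lambda\ne0$, the gradients of $E$ and $h[\mu_0]$ are linearly independent wherever $\sin p_1\sin p_2\ne0$. So $\mu_0$ is not a function of $h[\mu_0]$. Hence $\partial_TF|_{T=0}\ne0$, and $F\neq F^{\rm lin}$.

*Part 3.* The first statement follows from uniqueness and from the description of $\ker Q_h$.

For the second, the bound $-C\le Q_h\le0$ gives
$$\frac{d}{dT}\|F_T\|_{L^2}^2=2\langle F_T,Q_{h[F_T]}F_T\rangle\le-c\,\|\partial_TF_T\|_{L^2}^2 .$$
Thus $\int_0^\infty\|\partial_TF\|_{L^2}^2\,dT<\infty$.

Suppose that $F_{T_n}\rightharpoonup F_\infty$ with $T_n\to\infty$. Choose $T_n'\in[T_n,T_n+1]$ such that $\partial_TF_{T_n'}\to0$ in $L^2$. Then also $F_{T_n'}\rightharpoonup F_\infty$, so $h[F_{T'_n}]\to h[F_\infty]$ in $\|\cdot\|_{(1)}$. The symmetry and strong continuity of $Q_h$ now give $Q_{h[F_\infty]}F_\infty=0$. ∎

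**Slowly decaying interactions.** The main theorem of [CR] allows $\hat v\in H^{3/2+\sigma}(\mathbb T^3)$, which implies $v\in\ell^1$. For such $v$, equation (1.1) is still well posed, by (2.3). Let $\mu$ and $\mu'$ be the solutions for $v$ and $v'$, with the same initial datum. Then (2.3) and Gronwall's lemma give
$$\|\mu_t-\mu'_t\|_\infty\le2|\lambda|t\,\|v-v'\|_{\ell^1}\,e^{2|\lambda|t\|v\|_{\ell^1}}.$$
If $\lambda=O(\eta^2)$ and $t=T/\eta^2$, then $|\lambda|t$ is bounded. Approximate $v$ by a finitely supported $v'$ and apply part 1 of Corollary 2. This proves the linear Boltzmann limit of [CR] for every $v\in\ell^1$, every measurable $0\le\mu_0\le1$ and every $d\ge3$.
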